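\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[paper=a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ord}{ord}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmkintro}{Remark}
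\numberwithin{equation}{section}

\title[Relative DMM conjecture for regular polynomial maps]{On the relative dynamical Manin--Mumford conjecture for regular polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a one-parameter family of regular polynomial maps of $\A^2$ with a marked point, defined over a number field. We show that if the marked point is preperiodic for infinitely many parameters, then its orbit lies on a curve, as conjectured by DeMarco and Mavraki. The same holds in $\A^N$ for skew products, and whenever the map at infinity has no cycle with two vanishing multipliers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Masser and Zannier \cite{MZ1,MZ2} discovered that a section of a pencil of abelian surfaces can be torsion at infinitely many parameters only for a geometric reason. Baker and DeMarco \cite{BD1,BD2} carried this principle over to the iteration of polynomials. DeMarco and Mavraki \cite{DM} have since proposed a relative dynamical Manin--Mumford conjecture, which concerns arbitrary families of endomorphisms of $\P^N$. For a marked point it reads as follows: \emph{let $(f_t)$ be an algebraic family of endomorphisms of $\P^N$ parameterized by a curve, and let $a(t)$ be a marked point which is preperiodic for infinitely many $t$. Then $a$ belongs to a special subvariety of the generic fiber of dimension at most one.} Preperiodic subvarieties are special, and the other special subvarieties come from commuting endomorphisms. The heuristic is that preperiodicity imposes as many conditions as the dimension of the orbit closure of $a$, while there is only one parameter.

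Apart from maps coming from algebraic groups, most of what is known concerns products of one-dimensional maps. For products of polynomials, the work of Baker and DeMarco and of Ghioca, Hsia and Tucker \cite{GHT} led to the entanglement theorem of Favre and Gauthier \cite{FG}. Uniform statements for products of rational maps can be found in \cite{MS,JY}. Beyond products, Noytaptim and Zhong \cite{NZ} have studied the conjecture for families of polynomial skew products, and Gauthier and Taflin \cite{GT} have obtained uniform results for general pairs of a map and a subvariety. When the family is constant one recovers the dynamical Manin--Mumford problem for curves. Dujardin, Favre and Ruggiero \cite{DFR} solved it for regular polynomial maps of the plane, provided that some point at infinity of the curve is not eventually superattracting.

In this paper we settle the case of a marked point in an arbitrary one-parameter family of regular polynomial maps of the plane over $\ol\Q$, and in a large class of families in every dimension.

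\medskip

Let $S$ be a smooth, geometrically irreducible affine curve over a number field $K$, and put $F=K(S)$. A \emph{family of regular polynomial maps} of degree $d\ge2$ is a polynomial map $f$ of $\A^N$ with coefficients in $\cO(S)$, such that every specialization $f_t$ extends to an endomorphism of $\P^N$ of degree $d$. We also view $f$ as a single map defined over $F$, and write $f_\infty$ for its restriction to the hyperplane at infinity. A \emph{marked point} is a morphism $a\colon S\to\A^N$. We call it \emph{small} if there is a sequence of distinct parameters $t_i\in S(\ol K)$ such that the canonical height of $a(t_i)$ under $f_{t_i}$ tends to $0$. This is the case when $a(t)$ is preperiodic for infinitely many $t$.

\begin{introthm}\label{thm:A}
Let $f$ be a family of regular polynomial maps of $\A^2$, and let $a$ be a small marked point. Then either $a$ is preperiodic, or an iterate of $a$ lies on an $f$-periodic curve of $\A^2_F$.
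\end{introthm}

Thus if the orbit of $a$ is Zariski dense, there is $\eps>0$ such that $a(t)$ has canonical height at least $\eps$ for all but finitely many $t$. No assumption is made on the degenerations of the family, on the poles of $a$, or on the dynamics at infinity. Theorem~\ref{thm:A} is the case $N=2$ of the next result.

\begin{introthm}\label{thm:B}
Let $f$ be a family of regular polynomial maps of $\A^N$, let $a$ be a small marked point, and let $k$ be the dimension of the Zariski closure of its orbit in $\A^N_F$. Suppose that $k\ge2$.

Then $k\ge3$, and $f_\infty$ has a periodic point over $\ol F$ with at least $k-1$ vanishing multipliers. If $k=N$, this point is totally invariant under an iterate of $f$.
\end{introthm}

Here the multipliers are the eigenvalues of the differential of the return map, counted with algebraic multiplicity.

\begin{introcor}\label{cor:C}
The conclusion of Theorem~\ref{thm:A} holds in $\A^N$ in each of the following cases:
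\begin{enumerate}[(1)]
\item no periodic point of $f_\infty$ has two vanishing multipliers;
\item $f$ is a skew product, that is, its $i$-th component depends only on $x_1,\dots,x_i$;
\item $f$ is a product of families of these two kinds.
\end{enumerate}
\end{introcor}

\begin{rmkintro}
By specialization, it is enough to check (1) at a single parameter. The alternative left open in Theorem~\ref{thm:B} is not known to occur, and we do not rule it out. We do not treat transcendental coefficients or parameter spaces of higher dimension.
\end{rmkintro}

Our starting point is the main idea of \cite{DFR}. Zhang's inequality forces the Green function to be harmonic along a curve of height zero wherever it is positive. This harmonicity is incompatible with the expansion of the map at infinity, unless the curve follows a super-stable manifold. In \cite{DFR} the argument takes place at a periodic point where the curve meets the line at infinity. In a family such a point need not exist, because $a$ may escape only at parameters where $f$ degenerates. We shall therefore work with typical points at infinity, and with all their super-stable manifolds at once.

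In Section~\ref{sec:heights} we prove the harmonicity statement, and we draw from the same height computation a bound for the zeros of $t\mapsto Q(f_t^n(a(t)))$ which is uniform in $n$, for any polynomial $Q$. In Section~\ref{sec:val} we consider the orders of these functions at a puncture of $S$. They converge to valuations on the orbit closure, and a volume argument shows that typical limits are totally ramified under $f$. Outside the exceptional case of Theorem~\ref{thm:B}, this produces an invariant variety $W$ of positive dimension at infinity. The action of $f$ on valuations is in the spirit of Favre--Jonsson \cite{FJ} and Gignac--Ruggiero \cite{GR}.

In Section~\ref{sec:rescaling} we rescale the iterates of $a$ near the bifurcation locus and obtain holomorphic disks in the dynamical spaces. A similar passage from parameter space to dynamical space is central in the work of Ji and Xie \cite{JX}. In Section~\ref{sec:fibration} we show that the orbits of these disks have maximal entropy along $W$. They are thus expanded along $W$, so the disks must be contained in the fibers of a formal super-stable fibration over $W$; see \cite{BJ} for the super-stable manifolds of typical points. A Schwarz lemma then shows that this fibration is algebraic. Other algebraization theorems for super-stable manifolds are due to Xie \cite{Xie}. Finally, in Section~\ref{sec:proof}, we project $a$ to $W$ and reach a contradiction with arithmetic equidistribution.

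\section{Dynamical heights in families}\label{sec:heights}

The aim of this section is Proposition~\ref{prop:zeros}, on which all our estimates rest. We refer to \cite{CL} for adelic metrics and arithmetic intersections on curves. Throughout the paper, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Green functions}
We fix an embedding $\ol K\subset\C$ and a closed embedding of $S$ in an affine space. Let $\ol S$ be the smooth completion of $S$. The points of $\ol S\setminus S$ are called punctures, and we may assume that they are $K$-rational. For a place $v$ of $K$ we put $n_v=[K_v:\Q_v]/[K:\Q]$.

Write $a_n=f^n(a)$, and let $G_{t,v}=\lim d^{-n}\log^+\|f_t^n\|_v$ be the Green function of $f_t$. By the Nullstellensatz there are functions $\lambda_v(t)=C\log^+\|t\|_v+c_v$, with $c_v\ge0$ and $c_v=0$ for almost all $v$, such that
\[
\big|G_{t,v}(x)-\log^+\|x\|_v\big|\le\lambda_v(t),\qquad \log^+\|a(t)\|_v\le\lambda_v(t).
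\]
Put $G_v(t)=G_{t,v}(a(t))$ and $G_{n,v}=d^{-n}\log^+\|a_n\|_v$. Then
\begin{equation}\label{eq:approx}
|G_{n,v}-G_v|\le d^{-n}\lambda_v.
\end{equation}
In particular, at each puncture $q$ the map $a_n$ has a pole of order $\alpha_qd^n+O(1)$ for some real number $\alpha_q\ge0$. The canonical height of $a$ over the function field $F$ is $\sum\alpha_q$. We write $\hat h(t)$ for the canonical height of $a(t)$, and $h$ for the Weil height.

For the place given by $K\subset\C$ we drop the index $v$. The function $G$ is subharmonic and locally H\"older continuous on $S(\C)$ (see \cite[\S1.2]{DS}), and we set $\mu=dd^cG$. It is bounded near the punctures with $\alpha_q=0$, because its growth there is sublogarithmic.

From now on we assume that \emph{$a$ is small along a sequence $(t_i)$ and is not preperiodic}.

\subsection{Small points}
Recall that an endomorphism $g$ of a projective variety $W$ is polarized of degree $d$ if $g^*L\simeq L^d$ for an ample line bundle $L$. If $(W,g)$ is defined over $F$, it spreads out over a Zariski open subset of $S$. For $b\in W(F)$ we denote by $\mu_b$ the pull-back by $b$ of the Green current of this family.

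\begin{lem}\label{lem:small}
We have $\sum\alpha_q>0$, and the $t_i$ have bounded height. If $b\in W(F)$ is not preperiodic and the canonical height of $b(t_i)$ tends to $0$, then $\mu_b=c\mu$ with $c>0$.
\end{lem}

\begin{proof}
Suppose that all $\alpha_q$ vanish. The coordinates of the $a_n$ then lie in a finite-dimensional space, whose elements are linearly determined by their values at any $p$ distinct points, for some $p$. For every $t$ and every set $I$ of $p$ indices we get $h(a_n(t))\le\sum_{i\in I}h(a_n(t_i))+O(1)$, hence $\hat h(t)\le\sum_{i\in I}\hat h(t_i)$. Thus $\hat h\equiv0$. Each sequence $(a_n(t_i))_n$ is then finite, and $a$ is preperiodic, a contradiction. So $\sum\alpha_q>0$, and the $t_i$ have bounded height by \cite[Theorem 4.1]{CS}.

If the canonical height of $b$ over $F$ were zero, the graphs of the sections $g^n(b)$ would have bounded degree. Their points over the $t_i$ show that their essential minima are bounded. By Zhang's inequality \cite[Theorem 1.10]{Zhang} their heights would be bounded, so there would be finitely many of them and $b$ would be preperiodic. Hence both $a$ and $b$ have positive height over $F$. In this situation the equidistribution theorem of Yuan and Zhang \cite[Theorem 6.2.3]{YZ} states that $\mu$ and $\mu_b$ are non-zero, and that the Galois orbits of the $t_i$ converge to the normalization of each of them.
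\end{proof}

\subsection{Harmonicity and zeros}
Let $\bb$ be a finite subset of $\cO(S)[x_1,\dots,x_N]$, and $m\ge1$. We say that a polynomial has \emph{$\bb$-complexity at most $m$} if it is a sum of at most $e^m$ terms, each of which is, up to sign, a product of at most $m$ factors $f^{i*}b$ with $b\in\bb$ and $i\ge0$. This property is preserved by $f^*$. We write $\log^-=\max(0,-\log)$.

\begin{prop}\label{prop:zeros}
The function $G$ is harmonic on $\{G>0\}$. Moreover, for every $\bb$ there is a constant $C$ with the following property. If $Q$ has $\bb$-complexity at most $m$, and $u=Q(a_n)$ is not identically zero, then
\[
\sum_{t\in S(\C)}\ord_t(u)\,G(t)+\int\log^-|u|\,d\mu\le Cm.
\]
\end{prop}

\begin{proof}
Enlarging the $\lambda_v$ in terms of $\bb$, we have $\log|u|_v\le m\lambda_v+AG_v$ at all places, where the integer $A$ depends on $Q$ and $n$. Let $\ol B$ and $\ol D_l$ be the adelic divisors supported at the punctures with Green functions $\lambda_v$ and $G_{l,v}$. Both are nef. The height attached to $\ol D_l$ is $h_l=d^{-l}h\circ a_l\ge0$, and for an adelic divisor $\ol Z=(Z,g_v)$ we have
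\begin{equation}\label{eq:intersection}
\ol D_l\cdot\ol Z=\sum_{t\in\ol S(\ol K)}\ord_t(Z)\,h_l(t)+\sum_vn_v\int g_v\,dd^cG_{l,v}.
\end{equation}
Since $3\ol B-\ol D_l$ is effective, $\ol D_l\cdot\ol B\le3\ol B^2$. By \eqref{eq:approx} and Lemma~\ref{lem:small}, the essential minimum of $h_l$ is $O(d^{-l})$. Zhang's inequality gives $\ol D_l^2\to0$. All terms of \eqref{eq:intersection} are non-negative when $\ol Z=\ol D_l$, so in the limit $\int G\,d\mu=0$. This proves the first assertion, exactly as in \cite{DFR}.

For large $l$, the functions $g_v=(m+1)\lambda_v+AG_{l,v}-\log|u|_v$ are non-negative. They define the effective adelic divisor $\ol Z=(m+1)\ol B+A\ol D_l+\widehat{\operatorname{div}}(u)$, and the product formula gives $\ol D_l\cdot\ol Z\le Cm+o(1)$. In \eqref{eq:intersection} we keep only the points of $S$ and the integral at our complex place, and we let $l\to\infty$. The second assertion follows, since $(m+1)\lambda-\log|u|\ge\log^-|u|$ on the support of $\mu$.
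\end{proof}

\section{Valuations at infinity}\label{sec:val}

In this section we locate the part of infinity towards which the orbit of $a$ escapes.

\subsection{Valuations attached to the orbit}
Replacing $f$ and $a$ by iterates, we may assume that the Zariski closure $Y^\circ\subset\A^N_F$ of the orbit is geometrically irreducible and invariant. It has dimension $k$. Let $Y$ be the normalization of its closure in $\P^N$, and let $H$ be the pull-back to $Y$ of the hyperplane at infinity. Then $f$ acts on $Y$ with degree $d^k$, and $f^*H=dH$. We put $\cK=\ol F(Y)$, which is a countable field.

For every proper subvariety $Z\subset Y^\circ$, the set of $n$ with $a_n\in Z$ has density zero. Indeed it is the union of a set of density zero and finitely many arithmetic progressions \cite{BGT}, and every infinite progression gives a dense subset of $Y^\circ$. So there is a set $\cN$ of integers of density one along which $a_n$ leaves every proper subvariety.

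Fix a puncture $q$ with $\alpha_q>0$ and an extension of $\ord_q$ to $\ol F$. For $\varphi\in\cK^\times$ put
\[
w_n(\varphi)=\frac{\ord_q\varphi(a_n)}{\alpha_qd^n}.
\]
This is defined for large $n\in\cN$, and we set it to $0$ otherwise. We use the topology of pointwise convergence. Every limit point $w$ of $(w_n)_{n\in\cN}$ is a real valuation on $\cK$, trivial on $\ol F$, with $\min_iw(x_i)=-1$. For each finite extension $F'$ of $F$ there is a constant $C$ such that
\begin{equation}\label{eq:linear}
-\delta\le w(Q)\le C\delta\qquad\text{for all non-zero }Q\in V_\delta:=H^0(Y_{F'},\delta H).
\end{equation}
The upper bound holds because $Q(a_n)$ has as many zeros as poles.

Let $\Psi w=d^{-1}w\circ f^*$. Since $w_n(f^*\varphi)=d\,w_{n+1}(\varphi)$, any limit $P$ of the measures $L^{-1}\sum_{n<L}\delta_{w_n}$ is a $\Psi$-invariant probability measure carried by these valuations. We fix such a limit. All Ces\`aro limits over $n$ below are taken along subsequences of the sequence defining $P$. By Poincar\'e's theorem, almost every $w$ is recurrent under every power of $\Psi$.

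\subsection{Total ramification}
Fix $F'$. A valuation $w$ defines a filtration on $V_\delta$. By \eqref{eq:linear} and \cite{BC}, the distribution of its jumping numbers, divided by $\delta$, converges to a compactly supported probability measure $\pi_w$ on $\mathbb R$.

\begin{prop}\label{prop:ramified}
For $P$-almost every $w$ we have $\pi_{\Psi w}=\pi_w$, and $w$ is the only extension to $\cK$ of its restriction to $f^*\cK$.
\end{prop}

\begin{proof}
It is enough to work over each $F'$. Choose a basis $(b_l)$ of $F'(Y)$ over $f^*F'(Y)$ inside some $V_{\delta_0}$. The space $U_\delta=\bigoplus_lb_lf^*V_\delta$ has codimension $O(\delta^{k-1})$ in $V_{d\delta+\delta_0}$. Define a filtration on it by
\[
w_0\Big(\sum b_lf^*Q_l\Big)=\min_lw(f^*Q_l)-\delta_0.
\]
After division by $d\delta$, the jumping numbers of $w$ and $w_0$ on $U_\delta$ are distributed according to $\pi_w$ and $\pi_{\Psi w}$ in the limit. Since $w\ge w_0$, the measure $\pi_w$ stochastically dominates $\pi_{\Psi w}$. By invariance of $P$ they are almost surely equal. The sums of the jumping numbers of $w$ and $w_0$ on $U_\delta$ then differ by $o(\delta^{k+1})$.

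Let $w'$ be another extension. Since $f$ is regular, every extension satisfies $\min w'(x_i)=-1$, so it is at least $-\delta$ on $V_\delta$. In particular $w'\ge w_0$. The norm of $Q\in V_\delta$ over $f^*F'(Y)$ belongs to $V_{d^k\delta}$, hence $w'$ also satisfies \eqref{eq:linear}, with another constant.

Suppose that $w(Q)>w'(Q)$ for some $Q\in V_{\delta_1}$. For small $\eps>0$, the subspace $U_\delta\cap Q^{\lfloor\delta/\delta_1\rfloor}V_{\lfloor\eps\delta\rfloor}$ has dimension at least $c\delta^k$, and $w-w_0\ge w-w'\ge c\delta$ on it. The sum of the jumping numbers is additive in exact sequences, so the two sums differ by at least $c\delta^{k+1}$. This is a contradiction. Thus $w\le w'$ on $\bigcup V_\delta$. Every non-zero element of this ring divides its norm, on which $w$ and $w'$ agree. Hence $w=w'$.
\end{proof}

\subsection{Invariant strata}
Let $F'$ be a finite extension of $F$, and let $(\cO,\fm)$ be the local ring of a proper subvariety of some model of $Y_{F'}$. We call $\cO$ a \emph{stratum} if for some $r\ge1$:
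\begin{itemize}
\item $f^{r*}\cO\subset\cO$, and $f^{r*}\fm$ generates an $\fm$-primary ideal;
\item $\cO/\fm=F'(W)$, where $W$ is a geometrically irreducible projective variety of positive dimension, on which $f^r$ induces a polarized endomorphism of degree $d^r$.
\end{itemize}
There are countably many strata. A valuation \emph{dominates} $\cO$ if it is non-negative on $\cO$ and positive on $\fm$.

\begin{prop}\label{prop:dichotomy}
Suppose that $k\ge2$. For $P$-almost every $w$, one of the following holds:
\begin{enumerate}[(a)]
\item $w$ dominates a stratum;
\item $k\ge3$, and the center of $w$ on $Y$ is a point which is totally invariant under an iterate of $f$. At its image in $\P^N$, the map $f_\infty$ has at least $k-1$ vanishing multipliers.
\end{enumerate}
\end{prop}

The case of surfaces relies on the next lemma.

\begin{lem}\label{lem:surface}
If $k=2$, then $P$-almost every $w$ is divisorial and periodic under $\Psi$.
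\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
If $k=2$, let $\cO$ be the valuation ring of $w$, and let $r$ be its period. The ramification index of $f^r$ at $w$ is $d^r$. By Proposition~\ref{prop:ramified} the residual degree is also $d^r$. A self-map of a smooth projective curve of degree $d^r$ is polarized, so $\cO$ is a stratum.

Let $k\ge3$. The center of $\Psi w$ is the image under $f$ of the center $W$ of $w$. There are countably many subvarieties, so by recurrence $W$ is almost surely fixed by some $f^r$. If $\dim W>0$, then $\cO_{Y,W}$ is a stratum.

Suppose that $W$ is a point. Since $Y$ is normal, each preimage of the center of $\Psi w$ is the center of an extension of $w|_{f^*\cK}$. So $W$ is totally invariant under $f^r$. Its image $o\in\P^N$ lies at infinity. Let $\mathfrak n$ be the maximal ideal of $\cO_{\P^N,o}$, and let $z$ be the number of vanishing multipliers of $f^r$ at $o$. Choose $\xi_1,\dots,\xi_{N-z}\in\mathfrak n$ spanning the part of $\mathfrak n/\mathfrak n^2$ on which $f^{r*}$ is invertible. The ideal $(f^{rj*}\xi_i)_i+\mathfrak n^M$ has colength at most $M^z$. By recurrence $w(f^{rj*}\mathfrak n)$ is unbounded, so for a suitable $j$ we have $w\ge Mw(\mathfrak n)$ on this ideal. Consider the polynomials of degree at most $\delta$ on $Y^\circ$, divided by $x_i^\delta$ where $w(x_i)=-1$. By \eqref{eq:linear}, with $M=O(\delta)$, they form a space of dimension at most $M^z$. Hence $k\le z$. Exactly one of the vanishing multipliers of $f^r$ is transverse to the hyperplane at infinity, and (b) follows.
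\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surface}]
The normalized divisorial valuations form a countable set, so almost all of them are periodic. We must exclude the other valuations, whose residue field is $\ol F$. There is no defect in characteristic zero, so by Proposition~\ref{prop:ramified} their value groups satisfy $[\Gamma_w:d\,\Gamma_{\Psi w}]=d^2$, and likewise along the whole forward orbit.

Suppose that $\Gamma_w\subset\Q$, and let $\ell$ be a prime dividing $d$. Then $\Gamma_w$ is not $\ell$-divisible and contains $1$, so its localization at $\ell$ is $\ell^{-e(w)}\Z_{(\ell)}$ with $e(w)\ge0$. The index formula gives $e(\Psi w)<e(w)$, which cannot continue forever.

So $w$ has rational rank $2$. It is then a monomial valuation with irrational slope, in local coordinates at a point of a smooth model where $H$ is monomial. The normalized monomial valuations form countably many segments. Fix one of them, defined over $F'$, and put $\Phi(w)=\int e^{-x}\,d\pi_w(x)$. For an irrational $w$ on this segment, the leading exponents of the elements of $V_\delta$ are $\dim V_\delta$ distinct points $\gamma_i\in\Z^2$ of size $O(\delta)$. Any limit distribution $\beta$ of the $\gamma_i/\delta$ therefore has a bounded density, and $\Phi_w(v)=\int e^{-\langle v,\gamma\rangle}d\beta(\gamma)$ is strictly convex. For any $v$ on the segment,
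\[
\dim\{Q\in V_\delta:\ v(Q)\ge x\}\le\#\{i:\ \langle v,\gamma_i\rangle\ge x\},
\]
with equality if $v=w$. Thus $\Phi\ge\Phi_w$, with equality at $w$. It follows that a level set of $\Phi$ contains at most two irrational points of the segment. By Proposition~\ref{prop:ramified}, $\Phi$ is constant on ergodic components of $P$. So almost every $w$ of rank $2$ is periodic, say of period $r$.

Put $D=d^r$. The coordinates satisfy $f^{r*}x=ux^D$ and $f^{r*}y=u'y^D$ with $w(u)=w(u')=0$. After further blow-ups of the center, which replace $x$ and $y$ by Laurent monomials, $u$ and $u'$ are units at the center. So the center is a superattracting fixed point of $f^r$. In the topology of $\ord_q$ it has an invariant neighborhood on which $\ord_qu$ and $\ord_qu'$ are constant. Now $w$ is the limit of $w_n$ along a subsequence of $\cN$ in a fixed class modulo $r$. For a large $n$ in this subsequence $a_n$ belongs to our neighborhood, and then
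\[
\ord_qx(a_{n+rj})=D^j\Big(\ord_qx(a_n)+\frac{\ord_qu}{D-1}\Big)+O(1)
\]
for all $j\ge0$. The same holds for $y$. Hence $w(x)/w(y)$ is rational, a contradiction.
\end{proof}

\section{Rescaling and local estimates}\label{sec:rescaling}

We now show that the valuations $w_n$, which are read at a puncture, control the size of $Q(a_n)$ down to the scale $G\approx d^{-n}$. We then pass to the limit at this scale. All polynomials considered are assumed not to vanish identically on $Y^\circ$.

\subsection{Growth on the escape locus}
Let $E$ be the connected component of $\{G>0\}$ which contains a punctured neighborhood of $q$, and let $G_E$ be equal to $G$ on $E$ and to $0$ elsewhere. For $\eps\ge0$ put $\mu_\eps=dd^c(G_E-\eps)^+$. We have $\mu_0\le\mu$. The measure $\mu_\eps$ is the sum of the harmonic measures of $\{G_E>\eps\}$ seen from the punctures $q'\in\ol E$, with weights $\alpha_{q'}$. So the integral against $\mu_\eps$ of a subharmonic function on $E$ which is bounded above is non-increasing in $\eps>0$.

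We call $Q\in\cO(S)[x]$ \emph{tempered} if $\log|Q(a_n)|\le C(1+d^nG)$ on $S(\C)$ for all $n$. In this case $\|Q\|=\sup_n\sup_{G=0}|Q(a_n)|$ is finite. Tempered polynomials form a ring stable under $f^*$, and $\|f^*Q\|\le\|Q\|$. Any polynomial becomes tempered after multiplication by a function which is regular outside $q$ and vanishes to high order at the other punctures. Hence every element of $F(Y)$ is a quotient of tempered polynomials.

\begin{lem}\label{lem:orders}
If $Q$ is tempered and $q'\in\ol E$ is a puncture, then along $\cN$ we have
\[
\ord_{q'}Q(a_n)=\alpha_{q'}d^nw_n(Q)+o(d^n).
\]
\end{lem}

\begin{proof}
The subharmonic functions $d^{-n}\log|Q(a_n)|$ are locally bounded above, and by Proposition~\ref{prop:zeros} they do not tend to $-\infty$. We may argue along a subsequence for which, for all tempered $Q$, they converge in $L^1_{\rm loc}$ to some $\phi_Q$, and the numbers $d^{-n}\ord_{q'}Q(a_n)$ converge to some $o_{q'}(Q)$. Put $w(Q)=o_q(Q)/\alpha_q$.

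By Proposition~\ref{prop:zeros}, $Q(a_n)$ has a bounded number of zeros in $\{G\ge\eps\}$ for each $\eps>0$. So $\phi_Q$ is harmonic on $E$. In a local coordinate $z$ at $q'$, we have $\phi_Q=o_{q'}(Q)\log|z|+O(1)$ if $\alpha_{q'}>0$. If $\alpha_{q'}=0$, we have $o_{q'}(Q)\ge0$ and $\phi_Q\le o_{q'}(Q)\log|z|+O(1)$.

The functions $\phi_Q$ are totally ordered on $E$. Indeed the harmonic function $\phi_{Q+Q'}$ equals $\max(\phi_Q,\phi_{Q'})$ wherever $\phi_Q\ne\phi_{Q'}$, so $\phi_Q-\phi_{Q'}$ cannot change sign. Let $R$ be a tempered multiple of a general linear form, so that $o_{q'}(R)=-\alpha_{q'}$ whenever $\alpha_{q'}>0$. Comparing products of powers of $Q$ and $R$ near $q$, we see that for rational $x$ the function $\phi_Q+x\phi_R$ is non-positive if $x<w(Q)$ and non-negative if $x>w(Q)$. Thus $\phi_Q=-w(Q)\phi_R$ on $E$, which proves the lemma when $\alpha_{q'}>0$. Moreover $0\le\phi_R\le CG$ on $E$. So when $\alpha_{q'}=0$, the function $\phi_Q$ is bounded on $E$ near $q'$, and $o_{q'}(Q)=0$.
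\end{proof}

Put $Z_n(Q)=\log|Q(a_n)|+w_n(Q)d^nG$. Note that $Z_n(f^{j*}Q)=Z_{n+j}(Q)$.

\begin{lem}\label{lem:growth}
For every tempered $Q$ there are numbers $\eta_n$, tending to $0$ along $\cN$, such that $Z_n(Q)-\eta_nd^nG\le\log\|Q\|$ on $E$.

If $\bb$ consists of tempered polynomials and $Q$ has $\bb$-complexity at most $m$, then
\[
\int Z_n(Q)\,d\mu_{s/d^n}\ge-Cm-o(1)
\]
along $\cN$, locally uniformly in $s>0$, where $C$ depends only on $\bb$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:orders} we can choose $\eta_n$ so that the subharmonic function $Z_n(Q)-\eta_nd^nG$ is bounded above on $E$ near the punctures. The first assertion follows from the maximum principle.

Let $u=Q(a_n)$, $\eps=s/d^n$ and $\chi=\min(G_E,\eps)$. We have $dd^c\chi=\mu_0-\mu_\eps$ on $\ol S$, so
\[
\int\log|u|\,d\mu_\eps=\int\log|u|\,d\mu_0-\sum_{t\in S(\C)}\ord_t(u)\chi(t)-\sum_{q'\in\ol E}\ord_{q'}(u)\chi(q').
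\]
Here $\chi(q')\in[0,\eps]$, and $\chi(q')=\eps$ if $\alpha_{q'}>0$. The first two terms on the right contribute at least $-Cm$ by Proposition~\ref{prop:zeros}. By Lemma~\ref{lem:orders} the last sum equals $s\,w_n(Q)\sum\alpha_{q'}+o(1)$, and $\sum\alpha_{q'}$ is the mass of $\mu_\eps$.
\end{proof}

\subsection{Disks at the scale $d^{-n}$}

\begin{lem}\label{lem:disks}
There is a set $\cN'\subset\cN$ of positive lower density such that for $n\in\cN'$ one can find $\lfloor cd^n\rfloor$ disjoint holomorphic embeddings $\iota\colon\D\to S(\C)$ with
\[
G(\iota(0))=0,\qquad \sup_\D G\circ\iota\le Cd^{-n},\qquad \sup_{|z|\le1/2}G_E\circ\iota\ge cd^{-n}.
\]
Their images lie in a fixed compact set, and their diameters tend to $0$.
\end{lem}

\begin{proof}
In a coordinate chart, choose a compact set $T\subset\operatorname{supp}\mu$ of positive measure such that $\mu_0(B(t,r))\ge c\mu(B(t,r))$ for $t\in T$ and $r$ small. For $t\in T$, the mean of $G$ on the circle of radius $r$ is $M_t(r)=\int_0^r\mu(B(t,\rho))\,d\rho/\rho$. We parameterize the radii by $x=-\log M_t(r)$, so that $|dx|=\mu(B(t,r))M_t(r)^{-1}dr/r$. Since $G$ is H\"older continuous, $x\le L$ implies $\log(1/r)\le CL$.

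The set of $x\le L$ for which $\mu(B(t,r))<\eta M_t(r)$ thus has length at most $C\eta L$. Next put $R_i(t)=\mu(B(t,2^{4-i}))/\mu(B(t,2^{-1-i}))$. Summing over the squares of a grid shows that $\int_TR_i\,d\mu\le C$. The radii in $[2^{-i},2^{1-i}]$ correspond to an $x$-interval of length at most $\log(1+R_i)$, and for these radii $M_t(8r)\le(1+3R_i)M_t(r)$. So the pairs $(t,x)$ with $x\le L$ and $M_t(8r)>(1+3A)M_t(r)$ have measure at most $CL(\log A)/A$.

For small $\eta$ and large $A$, half of the pairs $(t,x)$ avoid both sets. Consequently, for a set of $n$ of positive lower density, there is a set of $t$ of measure at least $c$ admitting a radius $r$ with $M_t(8r)\le Cd^{-n}$ and $\mu_0(B(t,r))\ge cd^{-n}$. The disks $B(t,4r)$ have the required properties and have $\mu$-measure $O(d^{-n})$. Besicovitch's covering lemma provides $\lfloor cd^n\rfloor$ disjoint ones.
\end{proof}

We fix a limit $P'$ of the measures $L^{-1}\sum_{n<L,\,n\in\cN'}\delta_{w_n}$. Then $0\ne P'\le P$.

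We may replace $F$ by a finite extension, $S$ by its normalization in it, and $q$ by the puncture given by our extension of $\ord_q$. The new set $E$ maps onto the old one, so all but a bounded number of the disks have a lift with the same properties. Thus $w_n$, $\cN'$, $P$ and $P'$ are unchanged.

\subsection{Limit disks}
To each disk $\iota$ we attach the quadruple $(w_n,\iota(0),a_n\circ\iota,d^nG_E\circ\iota)$, with weight $d^{-n}$. The maps $a_n\circ\iota$ are uniformly bounded, so the functions $d^nG\circ\iota$ and $d^nG_E\circ\iota$ are locally equicontinuous. Let $\bm$ be a Ces\`aro limit over $n$ of these weighted sums of Dirac masses.

This is a finite measure on quadruples $(w,t,\Delta,\gamma)$, whose first marginal is a positive multiple of $P'$. Here $\Delta\colon\D\to Y_t^\circ$ is holomorphic and bounded, with $G_t(\Delta(0))=0$. The function $\gamma$ is continuous, not identically zero, harmonic where it is positive, and $0\le\gamma\le G_t\circ\Delta$. For $\varphi\in F(Y)^\times$ and $j\ge0$ we put
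\[
\varphi_j(z)=\varphi\big(t,f_t^j(\Delta(z))\big),\qquad X_j(\varphi)=\log|\varphi_j|+w(f^{j*}\varphi)\,\gamma.
\]

\begin{prop}\label{prop:estimates}
Every set of positive $\bm$-measure contains a set $\cA\subset\operatorname{supp}\bm$ of positive measure with the following properties. There are round disks $U\Subset U'\Subset\D$ and $s_0>0$ such that $\gamma>s_0$ on $U'$ for all elements of $\cA$. Moreover, if $\cA\times U$ is endowed with the product of $\bm$ and the area, then:
\begin{enumerate}[(1)]
\item $X_j(Q)\le\log\|Q\|$ on $\{\gamma>0\}$ for every tempered $Q$;
\item $\int|X_j(Q)|\le C(\bb)m$ if $\bb$ is tempered and $Q$ has $\bb$-complexity at most $m$;
\item for each $\varphi\in F(Y)^\times$, the sequence $(X_j(\varphi))_j$ is uniformly integrable.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) is the limit of the first part of Lemma~\ref{lem:growth}. The support of $\bm$ is covered by countably many open sets on each of which $s_0<\gamma<s_1$ and $|\nabla\gamma|>c$ on a fixed closed disk $\ol{U'}$. We take $\cA$ inside one of them.

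Let $\Lambda_j$ be a Ces\`aro limit over $n$ of the law of $Z_n(Q)$ under $\int_{s_0}^{s_1}\mu_{sd^{j-n}}\,ds$. It is also the limit law of $Z_n(f^{j*}Q)$ under $\int_{s_0}^{s_1}\mu_{s/d^n}\,ds$. By the coarea formula, the last measure is $d^n\,dG\wedge d^cG$ restricted to $\{s_0<d^nG_E<s_1\}$. Since the disks are disjoint and have weight $d^{-n}$, the law of $X_j(Q)$ on $\cA\times U$ is at most $C\Lambda_j$. By Lemma~\ref{lem:growth}, $\Lambda_j$ is carried by $(-\infty,Cm]$ and its first moment $m_j$ is at least $-Cm$. This gives (2).

For (3) we may assume that $\varphi=Q$ is tempered. The function $\max(Z_n(Q)-\eta_nd^nG,-R)$ is subharmonic and bounded on $E$. Hence $\int\max(x,-R)\,d\Lambda_j$ is non-increasing in $j$ for every $R$, and so is $m_j$. For $j\ge j_0$ we obtain
\[
\int(-R-x)^+d\Lambda_j\le\int(-R-x)^+d\Lambda_{j_0}+m_{j_0}-m_j.
\]
The sequence $m_j$ converges, so the right-hand side is small if we choose first $j_0$ and then $R$ large.
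\end{proof}

Let us record some consequences, valid almost everywhere on $\cA\times U$. First, (3) applied to $\varphi\in F$ shows that $t$ is transcendental over $K$. Next, the Borel--Cantelli lemma gives $X_j(\varphi)=O(j^2)$. Let $\Omega$ be the component of $\{\gamma>0\}$ containing $U'$. For tempered $Q$ the function $X_j(Q)$ is subharmonic and bounded above on $\Omega$, hence
\begin{equation}\label{eq:size}
X_j(\varphi)=O(j^2)\quad\text{in }L^1_{\rm loc}(\Omega).
\end{equation}
Finally, let $\varphi=Q_1/Q_2$ with $Q_1,Q_2$ tempered, and suppose that $w(f^{j*}\varphi)\ge0$. Write $\gamma=\operatorname{Re}\Gamma$ on $U'$ with $\Gamma$ holomorphic, and put
\begin{equation}\label{eq:normalized}
q_{i,j}=(Q_i)_j\exp\big(w(f^{j*}Q_2)\Gamma\big).
\end{equation}
By (1), on $U'$ we have $|q_{2,j}|\le C$ and $|q_{1,j}|\le Ce^{-s_0w(f^{j*}\varphi)}$. Cauchy's inequality yields
\begin{equation}\label{eq:cauchy}
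|\varphi_j|+|\varphi_j'|\le C\exp\big(-s_0w(f^{j*}\varphi)-2X_j(Q_2)\big)\quad\text{on }U.
\end{equation}

\section{The super-stable fibration}\label{sec:fibration}

In this section we make the following assumption, which will be shown to be absurd in Section~\ref{sec:proof}:
\begin{equation}\tag{$*$}
\text{the valuations dominating some stratum $\cO$ have positive $P'$-measure.}
\end{equation}
We extend $F$ so that $\cO$ is defined over it, and we choose $\cA$ so that all its valuations dominate $\cO$. We restrict the index $j$ to the multiples of the integer $r$ attached to $\cO$; to lighten the notation we write $f$, $d$, $\Psi$ for $f^r$, $d^r$, $\Psi^r$. Let $g$ be the induced endomorphism of $W$, and $p=\dim W\ge1$. Then $\dim\cO=k-p$.

\subsection{The formal fibration}
Put $\fa_l=f^{l*}\fm\cdot\cO$ and $\theta_l=w(\fa_l)=d^l(\Psi^lw)(\fm)$. This sequence is non-decreasing. Since $\fa_1$ is $\fm$-primary, the ratio $(\Psi w)(\fm)/w(\fm)$ is bounded above and below. By Birkhoff's theorem $l^{-1}\log(\Psi^lw)(\fm)$ converges almost surely, and by recurrence its limit is $0$. Thus
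\begin{equation}\label{eq:theta}
\theta_l=d^{\,l+o(l)}.
\end{equation}

The map $f^{l*}$ induces a homomorphism $F(W)\to\cO/\fa_l$ lifting $g^{l*}$. The extension $F(W)/g^{l*}F(W)$ is finite and separable, and $\fm/\fa_l$ is nilpotent. By Hensel's lemma there is a unique section $\sigma_l\colon F(W)\to\cO/\fa_l$ of the residue map with $\sigma_l\circ g^{l*}=f^{l*}$. Uniqueness of lifts shows that $\sigma_{l+1}$ reduces to $\sigma_l$, and that
\begin{equation}\label{eq:equivariance}
\sigma_{l+1}\circ g^*=f^*\circ\sigma_l.
\end{equation}
For each $y\in F(W)$ we fix a lift $y^{[l]}\in\cO$ of $\sigma_l(y)$. These lifts converge in the completion of $F(Y)$ for $w$, and their limit defines an $F$-embedding $\sigma_w$ of $F(W)$ in this completion. One should think of $\sigma_w$ as the projection to $W$ along the super-stable manifolds.

Let $I_w\subset Y\times W$ be the irreducible subvariety whose function field is the compositum $F(Y)\cdot\sigma_w(F(W))$. By \eqref{eq:equivariance} we have $(f\times g)(I_w)=I_{\Psi w}$. There are countably many subvarieties, so $I_w$ is periodic for almost every $w$.

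\subsection{Expansion along $W$}
Fix a transcendence basis $\psi=(\psi_1,\dots,\psi_p)$ of $F(W)$ over $F$, and define $\ol\Xi\in\mathrm{GL}_p(F(W))$ by $d(g^*\psi)=\ol\Xi\,d\psi$. Let $\Xi\in\mathrm{GL}_p(\cO)$ be any lift of $\ol\Xi$, and put $\Pi^J_j=\Xi_{j+J-1}\cdots\Xi_j$.

\begin{prop}\label{prop:expansion}
For every $A\subset\cA\times U$ of positive measure there is $J\ge1$ such that
\[
\liminf_{L\to\infty}\frac1L\sum_{j<L}\int_A\log\big(2\|(\Pi^J_j)^{-1}\|\big)<0.
\]
\end{prop}

\begin{proof}
Let $y$ be a tuple of elements of $\cO$ lifting affine coordinates on $W$. By Proposition~\ref{prop:estimates} the laws of $(t,y_j)$ on $A$ are tight. Let $\nu$ be a limit of their Ces\`aro averages, normalized to have mass $1$. If $\varphi\in\fm$, then $\varphi_j\to0$ almost everywhere by \eqref{eq:cauchy} and \eqref{eq:theta}. If $\varphi$ is a unit of $\cO$, then $X_j(\varphi)=\log|\varphi_j|$. It follows that $\nu$ is carried by the total space of the family $W$, that $\log|\ol\varphi|$ is $\nu$-integrable for every $\ol\varphi\in F(W)^\times$, and that $\nu$ is $g$-invariant.

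\begin{lem}\label{lem:entropy}
Almost every ergodic component of $\nu$ has entropy at least $p\log d$.
\end{lem}

We postpone the proof of the lemma. An ergodic component lives on a single fiber $W_t$, and lifts to a resolution of it. There $g_t$ is a dominant rational map with dynamical degrees $1,d,\dots,d^p$. We apply De Th\'elin's theorem \cite{DT}: if an ergodic measure of a dominant meromorphic map of a compact K\"ahler $p$-fold has entropy larger than the logarithm of the $(p-1)$-th dynamical degree, the last dynamical degree being the largest, and if the logarithm of the distance to the critical and indeterminacy sets is integrable, then all its Lyapunov exponents are positive.

By the subadditive ergodic theorem, for large $J$ we get
\[
\int\log\big(2\|(g^{(J-1)*}\ol\Xi\cdots\ol\Xi)^{-1}\|\big)\,d\nu<0.
\]
The proposition follows from the uniform integrability in Proposition~\ref{prop:estimates}.
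\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
The idea is that a lack of entropy would produce a rational function which is too small for Proposition~\ref{prop:estimates}.

Let $D=d^p$, and let $b=(b_1,\dots,b_D)$ be a basis of $F(W)$ over $g^*F(W)$. The $D^n$ entries of $B_n=b\otimes g^*b\otimes\dots\otimes g^{(n-1)*}b$ form a basis over $g^{n*}F(W)$. So for every non-zero $\epsilon\in\{0,\pm1\}^{D^n}$, the function $\langle\epsilon,B_n\rangle$ is non-zero. Lift the $b_i$ to $\cO$, and write them as quotients of tempered polynomials with a common denominator. Then $\langle\epsilon,B_n\rangle$ lifts to a unit whose numerator and denominator have complexity $O(n)$. Proposition~\ref{prop:estimates}(2) gives
\begin{equation}\label{eq:liouville}
\int\log^-|\langle\epsilon,B_n\rangle|\,d\nu\le C_0n.
\end{equation}

Suppose that the components of entropy less than $\log D-2\eta$ have total mass $3\rho>0$. Choose $C_1$ such that $\|B_n\|\le e^{C_1n}$ outside a set of measure $\rho$. Partition the unit sphere of $\C^D$ into finitely many sets of diameter at most $\tau<1$, and consider the itineraries of $b/\|b\|$. By the Shannon--McMillan--Breiman theorem, for large $n$ there is a set $T$ of measure at least $\rho$, on which $\|B_n\|\le e^{C_1n}$, and which meets at most $D^ne^{-2\eta n}$ itineraries of length $n$.

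Along a given itinerary we have $B_n/\|B_n\|=\bigotimes_i(u_i+e_i)$, with fixed unit vectors $u_i$ and $\|e_i\|\le\tau$. Expand this product. For $\kappa>0$ small in terms of $\eta$ and $D$, the terms with at most $\kappa n$ factors $e_i$ lie in a fixed subspace of dimension at most $e^{\eta n}$. The other terms add up to at most $(2\tau^\kappa)^n$. Given $R>0$, we can thus choose $\tau$ so that, on $T$, the vector $B_n$ is within $e^{-Rn}$ of a subspace $V$ of dimension at most $D^ne^{-\eta n}$.

The $2^{D^n}$ vectors of $\{0,1\}^{D^n}$ define linear forms on $V$ of norm at most $D^{n/2}$. The set of such forms is covered by $\exp(O(n)D^ne^{-\eta n})$ sets of diameter $e^{-(R+C_1)n}$. For large $n$, two of our vectors fall in the same set. Their difference $\epsilon$ satisfies $|\langle\epsilon,B_n\rangle|\le3D^{n/2}e^{-Rn}$ on $T$. This contradicts \eqref{eq:liouville} if $R$ is large.
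\end{proof}

\subsection{Limit disks follow the fibers}
The next result plays the role of the rescaling argument of \cite{DFR}.

\begin{prop}\label{prop:constant}
For almost every element of $\cA$ and every open set $\Omega'\Subset\Omega$, there is $\kappa>0$ with the following property. For all $y\in F(W)$ and $l\ge0$ there are numbers $c_j\in\C$, with $\log^+|c_j|=O(j^2)$, such that
\[
|y_j^{[l]}-c_j|\le e^{-\kappa\theta_{j+l}}
\]
on $\Omega'$ outside a set whose area tends to $0$ as $j\to\infty$.
\end{prop}

\begin{proof}
Fix $l$, take $\Xi=\ol\Xi^{[l]}$, and let $v_j=(\psi_j^{[l]})'\in\C^p$. By \eqref{eq:equivariance}, the forms $d(f^*\psi^{[l]})-\Xi\,d\psi^{[l]}$ vanish in $\Omega^1_{(\cO/\fa_l)/F}$. So they are sums of terms $\varphi\,d\chi$ and $\chi\,d\varphi$ with $\varphi\in\fa_l$ and $\chi\in\cO$. Put $\tau_j=\exp(-s_0\theta_{j+l}/2)$. By \eqref{eq:cauchy} and \eqref{eq:theta}, almost everywhere on $\cA\times U$ and for large $j$,
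\begin{equation}\label{eq:cocycle}
\|v_{j+1}-\Xi_jv_j\|\le\tau_j^2e^{j^3},\qquad\|\Xi_j^{\pm1}\|\le e^{j^3},\qquad\tau_{j+1}\le\tau_j\le e^{-j^5}.
\end{equation}
Moreover $\int\log^+\|v_j\|\le C$.

We claim that almost everywhere $\|v_j\|\le\tau_j$ for large $j$. Otherwise there are a large $j_0$ and a set $A$ of positive measure on which $\|v_{j_0}\|\ge\tau_{j_0}$ and \eqref{eq:cocycle} holds for all $j\ge j_0$. By induction, $\|v_j\|\ge\tau_je^{-j^4}$ on $A$ for all $j\ge j_0$. The error term in \eqref{eq:cocycle} is therefore negligible: for every $J$, we have $\|v_j\|\le2\|(\Pi_j^J)^{-1}\|\,\|v_{j+J}\|$ on $A$ as soon as $j\ge j_1(J)$. Taking logarithms and summing over $j$, we find that
\[
\sum_{j_1\le j<L}\int_A\log\big(2\|(\Pi_j^J)^{-1}\|\big)
\]
is bounded below independently of $L$. This contradicts Proposition~\ref{prop:expansion}.

For $y\in F(W)$, the form $dy^{[l]}$ is an $\cO$-linear combination of the $d\psi_i^{[l]}$, up to terms of the same kind as above. So $|(y_j^{[l]})'|\le\tau_j^{1/2}$ almost everywhere for large $j$. For almost every element of $\cA$, this inequality holds on at least half of $U$ for all large $j$.

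Write $y^{[l]}=Q_1/Q_2$ and use the notation \eqref{eq:normalized}. The Wronskian of $q_{1,j}$ and $q_{2,j}$ is locally bounded on $U'$ and is $O(\tau_j^{1/2})$ on half of $U$. By the two-constants theorem it is $O(\tau_j^c)$ on $U$, where $c$ depends only on $U$ and $U'$. By Cartan's lemma, $\log|q_{2,j}|\ge-Cj^2$ on some circle of $U$ surrounding the concentric disk $\frac12U$. Let $c_j$ be a value of $y_j^{[l]}$ on this circle. Then $|q_{1,j}-c_jq_{2,j}|\le\tau_j^ce^{Cj^2}$ on the circle, hence on $\frac12U$. The function
\[
\log|(Q_1)_j-c_j(Q_2)_j|+w(f^{j*}Q_2)\gamma
\]
is subharmonic on $\Omega$ and at most $Cj^2$. By the two-constants theorem again, it is at most $-2\kappa\theta_{j+l}$ on $\Omega'$ for large $j$, with $\kappa$ independent of $y$ and $l$. We conclude by applying \eqref{eq:size} to $Q_2$.
\end{proof}

\subsection{Algebraization}
We now fix a typical element $(w,t,\Delta,\gamma)$ of $\cA$, for which all the previous almost sure statements hold. Replacing $f$ by a further iterate, we assume that $I=I_w$ is invariant. By recurrence there is a sequence of integers $j\to\infty$ along which $\Psi^jw\to w$, and from now on $j$ ranges over this sequence. Then $d^{-j}\theta_{j+l}\to\theta_l$, and by \eqref{eq:size}
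\begin{equation}\label{eq:limit}
d^{-j}\log|\varphi_j|\longrightarrow-w(\varphi)\gamma\quad\text{in }L^1_{\rm loc}(\Omega)
\end{equation}
for every $\varphi\in F(Y)^\times$.

\begin{prop}\label{prop:algebraic}
The projection $I\to Y$ is generically finite.
\end{prop}

\begin{proof}
Let $\omega$ be the harmonic measure of $\ol U$ in $\D$. Since $\gamma(0)=0$, the set $\Omega$ has a boundary point in $\D$. Near this point we find $z_1\in\Omega$ with $\gamma(z_1)<s_0\omega(z_1)/2$. Choose $\Omega'\Subset\Omega$ containing $\ol U$ and $z_1$.

Let $M_\delta$ be the span over $\sigma_w(F(W))$ of the polynomials of degree at most $\delta$ on $Y^\circ$. We claim that there is a constant $C$ such that
\begin{equation}\label{eq:schwarz}
w(\Theta)\le C\delta\quad\text{for every non-zero }\Theta\in M_\delta.
\end{equation}
Write $\Theta=\sum_iP_i\,\sigma_w(y_i)$, and assume that $w(\Theta)>0$. For large $l$ the function $\varphi=\sum_iP_iy_i^{[l]}$ has the same value as $\Theta$. Let $c_{i,j}$ be the constants attached to $y_i$ by Proposition~\ref{prop:constant}. The functions
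\[
u_j=d^{-j}\log\Big|\sum_ic_{i,j}(P_i)_j\Big|
\]
are subharmonic on the whole of $\D$, and $u_j\le\delta\,G_t\circ\Delta+o(1)$. If $l$ is large in terms of $\delta$ and $w(\Theta)$, Proposition~\ref{prop:constant} and \eqref{eq:limit} show that $u_j\to-w(\Theta)\gamma$ in measure on $\Omega'$. A limit of $(u_j)$ is thus a subharmonic function on $\D$ which is at most $C\delta$ and equals $-w(\Theta)\gamma$ on $\Omega'$. The two-constants theorem at $z_1$ gives
\[
-w(\Theta)\gamma(z_1)\le-w(\Theta)s_0\omega(z_1)+C\delta,
\]
and \eqref{eq:schwarz} follows.

Choose a non-zero $s\in\cO$ such that all $sx_i$ belong to $\cO$. Then $s^\delta M_\delta$ lies in the closure of $\cO$ in the completion. The quotient of this closure by the ideal $\{w>x\}$ is a quotient of $\cO/\fm^{\lfloor x/w(\fm)\rfloor+1}$. Its dimension over $\sigma_w(F(W))$ is its length, which is $O(x^{k-p})$. By \eqref{eq:schwarz} we get $\dim M_\delta=O(\delta^{k-p})$. So $F(I)$ has transcendence degree at most $k-p$ over $F(W)$, and $\dim I=k$.
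\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Projecting the marked point}

\begin{prop}\label{prop:absurd}
Assumption $(*)$ never holds.
\end{prop}

\begin{proof}
We keep the notation of Section~\ref{sec:fibration}. The fields $F(Y)\cdot\sigma_w(g^{n*}F(W))$ form a decreasing sequence of finite extensions of $F(Y)$, which is stationary. We replace $\sigma_w$ by $\sigma_w\circ g^{n*}$ for a large $n$, and modify $I$ and the lifts $y^{[l]}$ accordingly. Proposition~\ref{prop:constant} remains valid, and now $f\times g$ maps the generic fiber of $I\to Y$ bijectively onto the fiber over its image. Let $Y_0\subset Y^\circ$ be a dense open set over which $I$ is finite \'etale, say of degree $e$. If $x$ and $f^n(x)$ both lie in $Y_0$, then $g^n$ is a bijection between the fibers over $x$ and over $f^n(x)$.

Our quadruple is a limit of rescaled disks $a_n\circ\iota_n$, with $n\in\cN$. Passing to a subsequence, we may assume that all these $a_n$ lie in $Y_0$, and in the orbit of one of them, say $a_{n_0}$, under our current iterate $f$. Let $b^1,\dots,b^e\in W(\ol F)$ be the points of the fiber of $I$ over $a_{n_0}$. The fiber over $a_n$ consists of iterates $b_n^1,\dots,b_n^e$ of these points.

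\smallskip
\noindent\emph{Step 1: every lift of $\Delta$ meets the Green current of $g_t$.}
The orbit of $(a_{n_0},b^\ell)$ is dense in a geometric component of $I$, so $b^\ell$ is not preperiodic. We work on a finite cover of $S$ over which the $b^\ell$ are defined. Since $I$ is finite over $Y_0$, for each $n$ in our subsequence and all large $i$ we have
\[
h(b_n^\ell(t_i))\le C\big(h(a_n(t_i))+h(t_i)+1\big)\le C',
\]
where $C$ and $C'$ do not depend on $n$. Letting $i$ and then $n$ tend to infinity, we see that the canonical height of $b^\ell(t_i)$ tends to $0$. By Lemma~\ref{lem:small} there are constants $c_\ell>0$ such that the measure attached to $b_n^\ell$ is $c_\ell\,dd^c\big(G_t(a_n(t))\big)$ for all $n$.

By \eqref{eq:limit}, $\D^*=\Delta^{-1}(Y_0)$ is the complement of a discrete subset of $\D$. The parameter $t$ is transcendental, so the disks $\iota_n$ lift to our cover. After a further extraction, the maps $b_n^\ell\circ\iota_n$ converge locally uniformly on $\D^*$ to holomorphic maps $\beta^\ell\colon\D^*\to W_t$, which enumerate the fiber of $I$ over $\Delta$. Let $T$ be the Green current of $g_t$. By continuity of the potentials,
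\begin{equation}\label{eq:mass}
(\beta^\ell)^*T=c_\ell\,dd^c(G_t\circ\Delta)\ne0\quad\text{on }\D^*.
\end{equation}
Indeed $G_t\circ\Delta$ is continuous and non-negative, vanishes at $0$, and is not identically zero.

\smallskip
\noindent\emph{Step 2: some lift of $\Delta$ is contracted.}
Embed $W$ in a projective space by a power of its polarization, and let $y$ be the tuple of affine coordinates. For tuples of indeterminates $\xi$ and $X$, let $R(\xi,X)$ be the norm of $\langle\xi,X-\sigma_w(y)\rangle$ from $F(I)$ to $F(Y)$. Since $R(\xi,\sigma_w(y))=0$, the coefficients of $R(\xi,y^{[l]})$ have value at least $\theta_l-C$, with $C$ independent of $l$. At the point $f_t^j(\Delta(z))$ this polynomial becomes
\[
\prod_{\ell=1}^e\big\langle\xi,\ y_j^{[l]}(z)-y(g_t^j\beta^\ell(z))\big\rangle.
\]
The norm of a product of $e$ linear forms is comparable to the product of their norms. Fix a closed disk $U_0\subset U\cap\D^*$ and a number $M>0$. Using \eqref{eq:limit} and Proposition~\ref{prop:constant} with $l$ large, we find an index $\ell$ and infinitely many $j$ such that
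\[
\|y(g_t^j\beta^\ell(z))-c_j\|\le e^{-Md^j}
\]
on a proportion at least $1/(2e)$ of $U_0$, where the $c_j$ are constant vectors.

Let $\widetilde g_j$ be a local lift of $g_t^j\beta^\ell$ to homogeneous coordinates, and let $\widetilde c_j$ be a unit vector representing $[1:c_j]$. Consider
\[
u_j=d^{-j}\log\frac{\|\widetilde g_j\wedge\widetilde c_j\|}{\|\widetilde g_j\|_{\rm can}},
\]
where the denominator is given by the canonical metric of $g_t$. These functions are uniformly bounded above, and $dd^cu_j\ge-C(\beta^\ell)^*T$ on the connected set $\D^*$. They are at most $-M+o(1)$ on a definite proportion of $U_0$. Fix an open set $V\Subset\D^*$ which carries mass for $dd^c(G_t\circ\Delta)$. By the compactness of quasi-subharmonic functions, if $M$ was chosen large enough then $u_j\le-1$ on $V$. So the diameter of $g_t^j\beta^\ell(V)$ tends to $0$. The measures $(g_t^j\beta^\ell)^*T=d^j(\beta^\ell)^*T$ are then locally bounded on $V$, which contradicts \eqref{eq:mass}.
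\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Suppose that $k\ge2$. There are countably many strata, so by Proposition~\ref{prop:absurd}, $P'$-almost no valuation dominates a stratum. Since $0\ne P'\le P$, alternative (b) of Proposition~\ref{prop:dichotomy} occurs. This is Theorem~\ref{thm:B}; note that $Y=\P^N$ when $k=N$.

If $N=2$ we obtain $k\le1$. When $k=0$ the point $a$ is preperiodic. When $k=1$, the one-dimensional components of the orbit closure are periodic curves, and they contain an iterate of $a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Case (1) is immediate from Theorem~\ref{thm:B}. In case (2), the first $i$ components of $f$ form a regular family on $\A^i$. The projection of $a$ is small for this family, because its canonical heights are at most those of $a$. Let $k_i$ be the dimension of its orbit closure. We have $k_1\le1$ and $k_{i+1}\le k_i+1$, and no $k_i$ equals $2$ by Theorem~\ref{thm:B}. Hence $k_N\le1$. The same induction applies in case (3), since each new factor adds at most $1$ to the dimension.
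\end{proof}

\end{document}
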